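# The Degrees of Freedom Region of MIMO Interference and X Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the degrees of freedom (DoF) region of the single-hop Gaussian MIMO network with any number of transmitters and receivers, any number of antennas at each node, and any set of unicast messages. The channel is constant. Links that carry a message are generic, and all other links are arbitrary. The region is a polytope with a single-letter description in terms of random subspaces. Relays, feedback and full-duplex cooperation do not enlarge it. The result covers the K-user MIMO interference channel, MIMO X networks, and cellular uplinks and downlinks. For these networks it proves the conjectured properties of spatial scale invariance, duality, equivalence of constant and time-varying channels, and optimality of linear schemes over time-varying channels.

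## 1. Introduction

Jafar and Fakhereddin [1] asked how many spatial degrees of freedom survive when antennas are distributed among users, and whether cooperation over the air can recover the loss. We answer both questions for all generic single-hop unicast networks.

### 1.1 Model

Throughout, $i$ denotes a transmitter, with $M_i$ antennas, $j$ a receiver, with $N_j$ antennas, and $e=(j,i)$ a link. The channel is

$$Y_j(t)=\sum_i H_{ji}X_i(t)+Z_j(t).$$

The complex matrices $H_e$ are fixed and known to all nodes. The noise is i.i.d. $\mathcal{CN}(0,I)$, and the total average power is at most $P$. For each $e=(j,i)$ in a set $\mathcal E$ of *message links*, transmitter $i$ has an independent message $m_e$ for receiver $j$. The interference channel has $\mathcal E$ equal to a perfect matching. The X network has $\mathcal E$ equal to all links.

The *DoF region* is the closure of the set of limits $d=\lim_{P\to\infty}R(P)/\log P$ of achievable rate tuples. We put $d_e=0$ for $e\notin\mathcal E$.

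The *assisted network* has, in addition, finitely many relays with any numbers of antennas. Transmitters may also listen and receivers may also transmit. All nodes are full duplex, and the new links are arbitrary fixed matrices, with independent unit noise at every receive antenna. The input of a node at time $t$ may be any function of its own messages and of all outputs of all nodes before time $t$. Receiver $j$ decodes from its own output.

Our genericity hypothesis is explicit. Let $\mathbb F_0$ be the field generated over $\mathbb Q$ by the entries of the $H_e$ with $e\notin\mathcal E$.

> **(G)** The entries of the matrices $H_e$, $e\in\mathcal E$, are algebraically independent over $\mathbb F_0$.

For every choice of the other links, including zero or rank-deficient ones, (G) holds for almost every choice of the message links. Some such hypothesis is needed, since rational coefficients can lower the DoF [18]. We call $H$ *generic* if all its entries are algebraically independent over $\mathbb Q$.

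### 1.2 Main theorem

For subspaces $V_i\subseteq\mathbb C^{M_i}$ and $W_j\subseteq\mathbb C^{N_j}$, define the *leakage*

$$\rho_{ji}=\dim\big((H_{ji}V_i+W_j)/W_j\big).$$

Let $\mathcal D(H,\mathcal E)$ be the set of $d$, supported on $\mathcal E$, for which there is a finitely supported random tuple of subspaces $(V_i,W_j)$ such that, for all $i$ and $j$,

$$\boxed{\ \sum_{j'} d_{j'i}\le \mathbb E\dim V_i,\qquad \sum_{i'} d_{ji'}\le N_j-\mathbb E\dim W_j,\qquad \mathbb E\rho_{ji}\le d_{ji}.\ }\tag{1}$$

**Theorem 1.**

(a) For every $H$ and $\mathcal E$, the DoF region of the assisted network is contained in $\mathcal D(H,\mathcal E)$.

(b) Under (G), every point of $\mathcal D(H,\mathcal E)$ is achievable without assistance.

Thus, under (G), both DoF regions equal $\mathcal D(H,\mathcal E)$.

Section 6 gives a finite algorithm for the generic region, several closed forms, and proofs of the conjectured properties.

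### 1.3 Previous results

*Two transmitters and two receivers.* These networks are understood for arbitrary antenna numbers [1, 3, 4]. Cooperation does not increase the DoF of the two-user MIMO interference channel [2].

*Larger interference channels.* The single-antenna channel has $K/2$ DoF [5, 6]. With $M$ antennas at every transmitter and $N$ at every receiver, $MN/(M+N)$ DoF per user are achievable, and this is optimal for large $K$ [7, 8]. The symmetric three-user case is treated in [9]. Wang, Sun and Jafar [10] conjectured that $MN/(M+N)$ is optimal in most of the regime $(M+N)^2\le (K+1)MN$, and verified many cases. Liu and Yang [11] settled the complementary regime and further cases, including symmetric cellular networks, and sketched a proof for a class of two-cell networks. For unequal antenna numbers or rank-deficient links, exact results cover special families, such as square direct links [12, 13].

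*Larger X networks.* The sum DoF is known for single antennas [14], and for equal antenna numbers and SIMO/MISO networks [15]. Even with single antennas, the region was known only in special cases [16]. Relays, feedback and cooperation do not increase the sum DoF of fully connected single-antenna X networks [17].

To our knowledge, no characterization for arbitrary antenna numbers was known even for the three-user interference channel.

### 1.4 Method

The converse shows that a vector of conditional entropies lies, up to a constant, in a scaled polytope of subrepresentations of a quiver. It adapts the induction on critical subspaces used for Brascamp–Lieb inequalities [19]. Related inequalities without our side information appear in [20, 21], and Sun [22] recently used related geometry for symmetric distributed linear computation. Cooperation is handled by a conditional independence argument in the spirit of dependence balance [23].

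Achievability rests on a new principle: *a generic memoryless channel can simulate, with no loss of DoF, a channel with memory whose delayed taps we choose.* The simulation applies differential operators to the polynomial constellations of [5, 6].

The single-antenna X network illustrates the use of memory. Put $a_i=\sum_jd_{ji}$ and $b_j=\sum_id_{ji}$, and suppose $a_i+b_j-d_{ji}\le1$. Let $z$ denote delay. Replace $H_e$ by the filter $H_e/q_e(z)$, where the $q_e$ are pairwise coprime, $\deg q_e=nd_e$ and $q_e(0)=1$. Transmitter $i$ sends the polynomial $x_i$ of degree less than $na_i$ whose residues modulo the $q_{ji}$ are its messages. The polynomial part of $\sum_iH_{ji}x_i/q_{ji}$ has degree less than $n(1-b_j)$. So the last $nb_j$ of the first $n$ outputs determine its partial fractions, and hence the desired messages. This resembles cross-subspace alignment [26]. Section 4 builds such a code for every point of (1), and Section 5 removes the memory.

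## 2. The subrepresentation polytope

A *representation* $E$ of a quiver (directed graph) assigns a finite-dimensional complex space $E_x$ to each vertex and a linear map $E_a:E_x\to E_y$ to each arrow $a:x\to y$. A *subrepresentation* $F$ is a family of subspaces with $E_aF_x\subseteq F_y$. A *homomorphism* is a family of linear maps commuting with the arrows. Let

$$\mathcal P(E)=\operatorname{conv}\{\underline{\dim}\,F: F\subseteq E\},\qquad f_E(\theta)=\max_{F\subseteq E}\ \theta\cdot\underline{\dim}\,F .$$

This is the Harder–Narasimhan polytope of [27] and its support function.

The *network representation* has a vertex for each transmitter $i$, each receiver $j$, and each message link $e=(j,i)$. The spaces are $\mathbb C^{M_i}$, $\mathbb C^{N_j}$ and $\mathbb C^{M_i}$, respectively. The arrows are:

- for $e=(j,i)\in\mathcal E$, the identity $e\to i$ and the map $H_e:e\to j$;
- for $(j,i)\notin\mathcal E$, the map $H_{ji}:i\to j$.

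We write a subrepresentation as $F=(V_i,W_j,U_e)$, and a point of $\mathcal P=\mathcal P(E)$ as $(v_i,w_j,u_e)$.

A vector $d$ lies in $\mathcal D(H,\mathcal E)$ if and only if some $(v,w,u)\in\mathcal P$ satisfies

$$\sum_jd_{ji}\le v_i,\qquad \sum_id_{ji}\le N_j-w_j,\qquad v_i-u_e\le d_e\quad(e=(j,i)\in\mathcal E).\tag{2}$$

Indeed, given (1), take $U_e=V_i\cap H_e^{-1}W_j$. Conversely, every subrepresentation has $\rho_e\le\dim V_i-\dim U_e$ on $\mathcal E$ and $\rho_e=0$ off $\mathcal E$.

Since $d_e\le v_i$, replacing $U_e$ by $0$ with a suitable probability lets us require $v_i-u_e=d_e$. In particular, $\mathcal D$ is a linear image of a rational polytope.

## 3. The converse

### 3.1 An entropy inequality

Fix $\sigma\in(0,1]$. Normalize differential entropy $h$ by subtracting $\log(\pi e\sigma^2)$ per complex dimension. Write $\pi_F$ for orthogonal projection onto $F$.

Let $E$ be a representation by Hermitian spaces of an acyclic quiver without parallel arrows. An *$L$-section* of $E$ consists of a random vector $\xi_x\in E_x$ and a $\sigma$-field $\mathcal G_x$ at each vertex, such that:

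**(S1)** For each arrow $a:x\to y$, we have $\mathcal G_y\subseteq\mathcal G_x$, and $\xi_y-E_a\xi_x$ is $\mathcal G_x$-measurable.

**(S2)** For all subspaces $F\subseteq F'\subseteq E_x$,
$$0\le h(\pi_{F'\cap F^\perp}\xi_x\mid \pi_{F'^\perp}\xi_x,\mathcal G_x)\le L\dim(F'/F).$$

**Lemma 1.** For every $\theta$ there is a constant $C(E,\theta)$ such that the entropies $\eta_x=h(\xi_x\mid\mathcal G_x)$ of every $L$-section satisfy
$$\theta\cdot\eta\le Lf_E(\theta)+C(E,\theta).$$

*Proof.* Induct on the total dimension of $E$, deleting vertices with $E_x=0$. Since the quiver is acyclic, $E$ has a filtration with one-dimensional steps, so $\mathcal P(E)$ is full-dimensional. Any $\theta$ is a nonnegative combination of the outer normals of the facets through a vertex that maximizes $\theta$, and $f_E$ is linear on that cone. We may therefore assume that $\theta$ is a facet normal.

Suppose some $F\ne0,E$ attains $f_E(\theta)$. Then $f_F(\theta)=f_E(\theta)$ and $f_{E/F}(\theta)=0$. Put $\xi'_x=\pi_{F_x}\xi_x$ and $\xi''_x=\pi_{F_x^\perp}\xi_x$, and identify $E_x/F_x$ with $F_x^\perp$.

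The pairs $(\xi''_x,\mathcal G_x)$ form an $L$-section of $E/F$. The pairs $(\xi'_x,\mathcal G_x\vee\sigma(\xi''_x))$ form an $L$-section of $F$. Property (S2) is inherited in both cases. For (S1) in the second case, $\xi''_y$ is determined by $\xi_x''$ and $\mathcal G_x$, and
$$\xi'_y-E_a\xi'_x=(\xi_y-E_a\xi_x)-\xi''_y+E_a\xi''_x .$$
The chain rule gives $\eta=\eta'+\eta''$, and the induction hypothesis applies to both terms.

Otherwise the facet has no vertices other than $0$ and $\underline{\dim}\,E$, so the quiver has at most two vertices. With one vertex, (S2) is the claim.

With two vertices, the facet is the segment from $0$ to $\underline{\dim}\,E$. Thus $\theta\cdot\underline{\dim}\,E=0$, while $\theta\cdot\underline{\dim}\,F<0$ for every $F\neq 0,E$. Hence $E$ is not a direct sum of two nonzero subrepresentations. By the normal form of a linear map, $E$ is a single isomorphism $E_a:\mathbb C\to\mathbb C$, with $a:x\to y$. Then $(\theta_x,\theta_y)$ is a positive multiple of $(1,-1)$, and (S1) gives
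$$\eta_y\ge h(\xi_y\mid\mathcal G_x)=\eta_x+\log|E_a|^2.\qquad\square$$

### 3.2 Proof of Theorem 1(a)

Consider a code of length $n$. Stack all outputs of the assisted network as
$$Y(t)=GX(t)+G'X'(t)+Z(t),$$
where $X$ contains the transmitters' inputs and $X'$ all other inputs. Choose $\sigma$ with $\sigma^2GG^*\prec I$. We may then write $Z=GZ^0+Z^1$, with independent Gaussian vectors $Z^0\sim\mathcal{CN}(0,\sigma^2I)$ and $Z^1$. Define
$$\xi_i(t)=X_i(t)+Z^0_i(t),\qquad \Pi_t=\big((\xi_i(\tau))_i,\,Z^1(\tau)\big)_{\tau<t}.$$

By induction, $\Pi_t$ determines all outputs before time $t$, and hence $X'(t)$. Let $m_{\cdot i}$ denote the messages of transmitter $i$ and $m_{j\cdot}$ those for receiver $j$. Then $X_i(t)$ is a function of $(m_{\cdot i},\Pi_t)$.

The likelihood of $\Pi_t$ given the messages is therefore a product of factors, each involving at most one $m_{\cdot i}$. Consequently:

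> Given $\Pi_t$, the pairs $(m_{\cdot i},\xi_i(t))$ and the vector $Z^1(t)$ are mutually independent. $\quad(*)$

At time $t$, define a section of the network representation:

| Vertex | Vector | $\sigma$-field generated by |
|---|---|---|
| $i$ | $\xi_i(t)$ | $\Pi_t,\ Z^1(t),\ (m_{\cdot i'},\xi_{i'}(t))_{i'\ne i}$ |
| $e=(j,i)$ | $\xi_i(t)$ | $\mathcal G_i$ and $m_e$ |
| $j$ | $Y_j(t)$ | $\Pi_t,\ m_{j\cdot}$ |

Property (S1) holds because $Y_j(t)-H_{ji}\xi_i(t)$ is $\mathcal G_i$-measurable, and the only message of $m_{j\cdot}$ that can be missing from $\mathcal G_i$ is $m_{ji}$.

Each vector is a signal plus white noise of variance at least $\sigma^2$, with the noise independent of the signal and the $\sigma$-field jointly. This gives the lower bound in (S2). The Gaussian maximum-entropy bound gives the upper bound, with $L_t=\log(1+P_t)+O(1)$, where $P_t$ is the total power at time $t$.

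By $(*)$, $\eta_i(t)=h(\xi_i(t)\mid\Pi_t)$ and $\eta_e(t)=h(\xi_i(t)\mid\Pi_t,m_e)$. Also $h(\xi_i(t)\mid\Pi_t,m_{\cdot i})=0$. Fano's inequality, the chain rule and $(*)$ now give, up to $o(n)$,

$$n\sum_jR_{ji}\le I(m_{\cdot i};\Pi_{n+1})=\sum_tI(m_{\cdot i};\xi_i(t)\mid\Pi_t)=\sum_t\eta_i(t),$$

$$n\sum_iR_{ji}\le h(Y_j^n)-h(Y_j^n\mid m_{j\cdot})\le\sum_t\big(N_jL_t-\eta_j(t)\big),$$

$$\sum_t\big(\eta_i(t)-\eta_e(t)\big)=\sum_tI(m_e;\xi_i(t)\mid\Pi_t)\le H(m_e)=nR_e.$$

Let $\bar\eta=\frac1n\sum_t\eta(t)$. Lemma 1, Jensen's inequality and $f_E\ge0$ give $\theta\cdot\bar\eta\le f_E(\theta)\log(1+P)+O_\theta(1)$. Let $n\to\infty$ and then $P\to\infty$ along subsequences. The bounded vectors $\bar\eta/\log P$ converge to a point of $\mathcal P$ that satisfies (2). $\square$

## 4. A linear code for a channel with memory

Assume (G). Since the DoF region is closed, it suffices to treat a rational point $(v,w,u)\in\mathcal P$ satisfying (2) with $d_e=v_i-u_e$.

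Let $\mathbb F\subset\mathbb C$ be the field generated by all entries of $H$, and let $\Lambda=\mathbb C[z]/(z^n)$.

**Proposition 2.** For some $n$ with all $nd_e$ integers, there is a unital ring homomorphism $\varphi:\mathbb F\to\Lambda$ with the following property. The noiseless network
$$y_j=\sum_i\varphi(H_{ji})x_i,\qquad x_i\in\Lambda^{M_i},$$
has $\mathbb C$-linear encoders and decoders that deliver $nd_e$ complex symbols on every message link $e$.

The proof occupies this section.

### 4.1 Rigid chains

Call a subrepresentation $F\subseteq E$ *rigid* if $\operatorname{Hom}(F,E/F)=0$.

**Lemma 3.** For some $n$ there are rigid subrepresentations $F^0\supseteq F^1\supseteq\dots\supseteq F^{n-1}$ whose dimension vectors have average $(v,w,u)$.

*Proof.* Among distributions on subrepresentations with mean dimension vector $(v,w,u)$, maximize the expected square of the total dimension. This is a finite rational linear program in the weights of the dimension vectors, so it has a rational optimum.

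If $F$ and $F'$ in the support were incomparable, moving equal weight from them to $F\cap F'$ and $F+F'$ would preserve the mean and increase the objective. If $\psi:F\to E/F$ were a nonzero homomorphism, splitting the weight of $F$ equally between $\ker\psi$ and the preimage in $E$ of $\operatorname{im}\psi$ would do the same. So the support is a chain of rigid subrepresentations. List them with repetitions according to their weights. $\square$

Genericity restricts how the members of such a chain fit together.

**Lemma 4.** Let $F=(V,W,U)\subseteq F'=(V',W',U')$ be rigid.

(a) Let $J$ be a nonempty set of message links out of transmitter $i$. If $\bigcap_{e\in J}U_e\ne0$, then
$$\sum_{e\in J}\big(\dim V_i'/V_i-\dim U'_e/U_e\big)\le\dim V_i'/V_i .$$

(b) Let $J$ be a set of message links into receiver $j$. If
$$\sum_{e=(j,i)\in J}\big(\dim U'_e/U_e-\dim V'_i/V_i\big)>\dim W'_j/W_j,$$
then $W'_j+\sum_{e=(j,i)\in J}H_eV_i'=\mathbb C^{N_j}$.

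*Proof.* A *perturbation* is a family of linear maps $\delta_a:E_x\to E_y$, one for each arrow $a:x\to y$, that vanishes on the arrows $i\to j$. We claim that for every perturbation there are endomorphisms $f_x$ of $E_x$ such that

$$\delta_a+E_af_x-f_yE_a\ \text{ maps }F_x\text{ into }F_y\text{ and }F'_x\text{ into }F'_y .\tag{3}$$

First suppose $\delta$ also vanishes on the arrows $e\to i$. By (G), there is a derivation $\partial$ of the field $\mathbb C$ that vanishes on $\mathbb F_0$ and satisfies $\partial H_e=\delta_{e\to j}$ entrywise. Thus $\partial E_a=\delta_a$ for all $a$.

Let the columns of $g_x$ be a basis adapted to $F_x\subseteq F'_x\subseteq E_x$. The matrix $g_y^{-1}E_ag_x$ is block triangular, and so is its entrywise derivative. With $f_x=(\partial g_x)g_x^{-1}$, that derivative is $g_y^{-1}(\delta_a+E_af_x-f_yE_a)g_x$. This gives (3).

For general $\delta$, apply this case to the maps $\delta_{e\to j}-H_e\delta_{e\to i}$, and then subtract $\delta_{e\to i}$ from $f_e$. The claim follows.

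If $\delta$ preserves $F$, then by (3) the family $f$ induces a homomorphism $F\to E/F$. By rigidity, $f$ then preserves $F$. The same holds for $F'$.

(a) Take $0\ne x\in\bigcap_JU_e$ and arbitrary $y_e\in V'_i$ for $e\in J$. Choose $\delta_{e\to i}$ with image in $V_i'$ and $\delta_{e\to i}x=y_e$, and set all other $\delta_a$ to zero. Then $\delta$ preserves $F'$, so $f$ does too. By (3),
$$y_e\equiv f_ix-f_ex\pmod{V_i},\qquad f_ix\in V'_i,\quad f_ex\in U'_e .$$
Hence the map
$$V_i'/V_i\oplus\bigoplus_JU'_e/U_e\to\bigoplus_JV_i'/V_i,\qquad (y,(x_e))\mapsto(y-x_e)_e,$$
is onto. Compare dimensions.

(b) By counting dimensions, there are $x_e\in U'_e\cap V_i$, for $e=(j,i)\in J$, with $\sum_JH_ex_e\in W_j$ and $x_{e_0}\notin U_{e_0}$ for some $e_0$. Let $y\in\mathbb C^{N_j}$. Choose $\delta_{e_0\to j}$ to vanish on $U_{e_0}$ and to send $x_{e_0}$ to $y$, and set all other $\delta_a$ to zero. Then $\delta$ preserves $F$, so $f$ does too.

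On the arrow $e\to i$, (3) gives $f_ex_e-f_ix_e\in V_i'$. Since $f_ix_e\in V_i$, we get $f_ex_e\in V'_i$. Applying (3) on the arrows $e\to j$ and summing over $J$ gives
$$y+\sum_JH_ef_ex_e-f_j\sum_JH_ex_e\in W'_j .$$
The last term lies in $W_j$. So $y\in W'_j+\sum_JH_eV'_i$. $\square$

### 4.2 Ranks of polynomial multiplication maps

Let $\mathsf P_s$ be the space of complex polynomials of degree less than $s$.

Let $\Gamma$ be a bipartite graph on *rows* and *columns*. Each vertex has an integer size $s\ge0$, and every edge $(r,c)$ satisfies $s(c)\le s(r)$. Attach to each edge a polynomial $p_{rc}$ of degree at most $s(r)-s(c)$, and put $p_{rc}=0$ on non-edges. The matrix $(p_{rc})$ defines a linear map
$$\Phi:\bigoplus_c\mathsf P_{s(c)}\to\bigoplus_r\mathsf P_{s(r)}.$$

**Lemma 5.** The generic rank $\operatorname{rk}(\Gamma)$ of $\Phi$ equals the least total size $\tau(\Gamma)$ of a vertex cover. In particular, $\Phi$ is generically onto if every set of rows has total size at most that of its neighbourhood.

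*Proof.* Clearly $\operatorname{rk}\le\tau$. For the reverse inequality, delete vertices of size zero. Identify $\mathsf P_s$ with the binary forms of degree $s-1$. Then $GL_2$ acts by substitution, compatibly with multiplication.

We first show that for any subspaces $X,Y\subseteq\mathsf P_s$, some $g\in GL_2$ satisfies
$$\dim(X+gY)=\min(s,\dim X+\dim Y).\tag{4}$$
The translates of $X$ under $z\mapsto z+a$ form a rational curve in the Grassmannian, so they have a limit as $a\to\infty$. The limit is translation invariant, hence closed under differentiation, hence equal to $\mathsf P_{\dim X}$. Similarly, after reversing coefficients, the orbit closure of $Y$ contains $z^{s-\dim Y}\mathsf P_{\dim Y}$. The sum of these two limits has the largest possible dimension. This is an open condition, which proves (4).

By max-flow min-cut, $\tau(\Gamma)$ is the largest total of nonnegative edge weights whose sum at each vertex is at most its size. An extreme maximizer is supported on a forest, and this forest has the same value of $\tau$. So we may assume that $\Gamma$ is a forest, and induct on the number of edges. The case of no edges is trivial.

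Removing an edge $(r,c)$ splits $\Gamma$ into disjoint graphs $\Gamma_1\ni c$ and $\Gamma_2\ni r$. Take generic maps $\Phi_1,\Phi_2$ on them, and let $p_{rc}=1$. Let $X$ be the projection of $\ker\Phi_1$ to $\mathsf P_{s(c)}\subseteq \mathsf P_{s(r)}$. Let $Y$ be the intersection of $\operatorname{im}\Phi_2$ with the summand $\mathsf P_{s(r)}$. Then
$$\operatorname{rank}\Phi=\operatorname{rk}(\Gamma_1)+\operatorname{rk}(\Gamma_2)+\dim\big((X+Y)/Y\big),$$
$$\dim X=s(c)-\operatorname{rk}(\Gamma_1)+\operatorname{rk}(\Gamma_1-c),\qquad \dim Y=\operatorname{rk}(\Gamma_2)-\operatorname{rk}(\Gamma_2-r).$$
Applying $g$ to all entries of $\Phi_2$ preserves its rank and replaces $Y$ by $gY$. By (4),
$$\operatorname{rk}(\Gamma)\ge\min\{s(c)+\operatorname{rk}(\Gamma-c),\ s(r)+\operatorname{rk}(\Gamma-r)\}.$$
By induction the right side is $\tau(\Gamma)$, since every cover contains $c$ or $r$.

For the last assertion, a cover that omits a set of rows contains its neighbourhood. $\square$

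We need one family of graphs. The rows are divided into groups $\mathsf R_e$. The columns are divided into groups $\mathsf C_e$ and one shared group $\mathsf C_0$. All sizes are at most $n$. A row in $\mathsf R_e$ is adjacent to every column in $\mathsf C_e\cup\mathsf C_0$ of no larger size. Put
$$c_e(\ell)=\#\{r\in \mathsf R_e:s(r)=\ell\}-\#\{c\in \mathsf C_e:s(c)=\ell\},\qquad c_0(\ell)=\#\{c\in \mathsf C_0:s(c)=\ell\}.$$
For either kind of subscript, put $\gamma(t)=\sum_{\ell>t}c(\ell)$.

**Lemma 6.** For such a graph, $\Phi$ is generically onto if the following hold.

1. $\gamma_e(t)\ge0$ for all $e$ and all $t\ge0$.
2. The total size of the rows is at most that of the columns.
3. Whenever $\ell\ge1$ and $\sum_{e\in J}c_e(\ell)>c_0(\ell)$, we have $\sum_{e\in J}\gamma_e(t)\ge\gamma_0(t)$ for all $t\ge\ell$.

*Proof.* Put $S(t)=\sum_{\ell\le t}\ell\,c(\ell)$ and $g_e(t)=\max_{0\le t'\le t}S_e(t')$. Consider a set of rows whose largest size in $\mathsf R_e$ is $t_e$, with $t_e=0$ if it has no row there. Its size minus that of its neighbourhood is at most $\sum_eS_e(t_e)-S_0(\max_et_e)$. By Lemma 5, it suffices to show that
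$$\Delta(t):=\sum_eg_e(t)-S_0(t)\le0\qquad(0\le t\le n).$$

Suppose $\ell$ is least with $\Delta(\ell)>0$. Then $\ell\ge1$. Let $J=\{e:g_e(\ell)>g_e(\ell-1)\}$. For $e\in J$, we have $g_e(\ell)=S_e(\ell)$ and $g_e(\ell)-g_e(\ell-1)\le\ell c_e(\ell)$. Since $\Delta(\ell)>\Delta(\ell-1)$, it follows that $\sum_Jc_e(\ell)>c_0(\ell)$.

Summation by parts gives
$$S(n)-S(t)=t\gamma(t)+\sum_{t'\ge t}\gamma(t').$$
Condition 1 therefore gives $S_e(n)\ge g_e(\ell)$ for every $e$. Condition 3 gives $\sum_J(S_e(n)-S_e(\ell))\ge S_0(n)-S_0(\ell)$. Together these imply $\sum_eS_e(n)-S_0(n)\ge\Delta(\ell)>0$, contradicting condition 2. $\square$

### 4.3 Proof of Proposition 2

Take the chain $F^t=(V^t,W^t,U^t)$ of Lemma 3, and put $F^n=0$, which is also rigid. At each vertex choose a basis adapted to the chain. Give each basis vector $b$ the *level* $\lambda(b)\in\{0,\dots,n\}$ for which $F^t$ is spanned by the vectors with $\lambda(b)>t$.

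At each vertex, form the signal space $\bigoplus_b\mathsf P_{\lambda(b)}\,b\subseteq\Lambda\otimes E_x$. Call these spaces $\mathcal V_i$, $\mathcal W_j$ and $\mathcal U_e$. Their dimensions are $nv_i$, $nw_j$ and $nu_e$.

Call a polynomial matrix between two vertices *admissible* if its $(b',b)$ entry has degree at most $\lambda(b')-\lambda(b)$, and is zero when this number is negative. Admissible matrices map signal spaces into signal spaces. The constant matrices $E_a$ are admissible.

For each message link $e=(j,i)$, let $A_e(z)$ and $B_e(z)$ be admissible matrices for the arrows $e\to i$ and $e\to j$. We show that two properties hold for generic choices.

**Transmitter property.** For each $i$, the map
$$\mathcal V_i\oplus\bigoplus_e\mathcal U_e\to\bigoplus_e\mathcal V_i,\qquad (x,(x_e))\mapsto(x-A_ex_e)_e,\tag{5}$$
is onto. Here $e$ ranges over the message links out of $i$.

First replace $x$ in component $e$ by $G_ex$, where $G_e$ is an admissible endomorphism. The resulting map has the form of Lemma 6, with sizes $\lambda$. Both $\mathsf R_e$ and $\mathsf C_0$ are copies of the basis at $i$, and $\mathsf C_e$ is the basis at $e$. Thus
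$$\gamma_e(t)=\dim V_i^t-\dim U_e^t,\qquad\gamma_0(t)=\dim V_i^t .$$
Condition 1 holds because $U_e^t\subseteq V_i^t$. Condition 2 is $\sum_ed_e\le v_i$.

If the conclusion of condition 3 fails at some $t\ge\ell$, then $\bigcap_JU_e^t\ne0$, and hence $\bigcap_JU_e^\ell\ne0$. Lemma 4(a), applied to $F^\ell\subseteq F^{\ell-1}$, gives $\sum_Jc_e(\ell)\le c_0(\ell)$. So condition 3 holds.

Admissible endomorphisms form a finite-dimensional unital algebra, so a generic $G_e$ has an admissible inverse. Replacing $A_e$ by $G_e^{-1}A_e$ shows that (5) is onto for some choice of the $A_e$, and therefore for a generic choice.

**Receiver property.** For each $j$, the map
$$\bigoplus_e\Lambda^{M_i}/\mathcal U_e\to\Big(\bigoplus_e\Lambda^{M_i}/\mathcal V_i\Big)\oplus\Lambda^{N_j}/\mathcal W_j,\qquad (x_e)\mapsto\Big((A_ex_e)_e,\ \sum_eB_ex_e\Big),\tag{6}$$
is injective. Here $e=(j,i)$ ranges over the message links into $j$.

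Pair $f,g\in\Lambda$ by the coefficient of $z^{n-1}$ in $fg$. The dual of $\Lambda/\mathsf P_\lambda$ is then $\mathsf P_{n-\lambda}$, and multiplication by a polynomial is self-adjoint. So the transpose of (6) has the form of Lemma 6, with sizes $n-\lambda$. Now $\mathsf R_e$, $\mathsf C_e$ and $\mathsf C_0$ are the bases at $e$, $i$ and $j$. For $t<n$ and $t'=n-1-t$,
$$\gamma_e(t)=\dim V_i^{t'}-\dim U_e^{t'},\qquad\gamma_0(t)=N_j-\dim W_j^{t'} .$$
Condition 1 holds as before. Condition 2 is $\sum_ed_e\le N_j-w_j$.

Condition 3 is trivial for $t\geq n$, so let $\ell\le t<n$. Its hypothesis is that of Lemma 4(b) for $F^{n-\ell}\subseteq F^{n-\ell-1}$. Since $F^{t'}\supseteq F^{n-\ell-1}$, that lemma gives
$$W_j^{t'}+\sum_JH_eV_i^{t'}=\mathbb C^{N_j}.$$
Modulo $W_j^{t'}$, the summand for $e$ has dimension at most $\gamma_e(t)$. This proves condition 3.

**Choice of the channel.** The two properties, and the invertibility of every $A_e(0)$, are nonempty Zariski-open conditions defined over $\mathbb Q$ on the coefficients in the adapted bases. Choose these coefficients algebraically independent over the field generated by $\mathbb F$ and the entries of the bases. Then all the conditions hold. Put
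$$\tilde H_e=B_eA_e^{-1}\bmod z^n\quad(e\in\mathcal E),\qquad\tilde H_e=H_e\quad(e\notin\mathcal E).$$

In the standard bases, the entries of the $\tilde H_e(0)$, $e\in\mathcal E$, are algebraically independent over $\mathbb F_0$. Indeed, any relation among them would hold identically in the coefficients. It would then specialize at $A_e=I$, $B_e=H_e$ to a relation contradicting (G).

Consequently, the substitution $H\mapsto\tilde H$, fixing $\mathbb F_0$, sends every nonzero polynomial in the message-link entries to a unit of $\Lambda$. It therefore extends to a homomorphism $\varphi:\mathbb F\to\Lambda$.

**The code.** The message space of $e=(j,i)$ is $\mathcal V_i/A_e\mathcal U_e$, which has dimension $nd_e$. By (5), transmitter $i$ can choose $x_i\in\mathcal V_i$, linearly in its messages, so that its class in each of these quotients is the corresponding message.

Receiver $j$ reduces its output modulo $\mathcal W_j$. This removes every link outside $\mathcal E$. Since $\tilde H_eA_e\mathcal U_e=B_e\mathcal U_e\subseteq\mathcal W_j$, the result depends only on the desired messages. If it is zero, then $(A_e^{-1}x_i)_e$ lies in the kernel of (6). Hence $x_i\in A_e\mathcal U_e$ for each desired $e$, and all desired messages are zero. A linear decoder therefore exists. $\square$

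## 5. Removing the memory

The following proposition completes the proof of Theorem 1(b).

**Proposition 7.** If a homomorphism $\varphi$ and a code as in Proposition 2 exist, then $d$ is achievable on the constant Gaussian network $H$.

*Proof.*

**Step 1: a noiseless code for $H$.** The constant term of $\varphi$ embeds $\mathbb F$ in $\mathbb C$. Adjoin to its image the finitely many coefficients of the encoders, the decoders and $\varphi(H)$. This gives a finitely generated $\mathbb F$-algebra over which the code and $\varphi$ are defined. Reduce modulo a maximal ideal. By the Nullstellensatz, the quotient is a finite field extension $\mathbb L$ of $\mathbb F$.

Correct decoding is a matrix identity, so it survives the reduction. We now have an $\mathbb L$-linear code over $\Lambda_{\mathbb L}=\mathbb L[z]/(z^n)$, and a homomorphism
$$\varphi:\mathbb F\to\Lambda_{\mathbb L},\qquad\varphi(a)\equiv a\pmod z.$$

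Regard $\Lambda_{\mathbb L}$ as an $\mathbb F$-vector space through $\varphi$. Its filtration by powers of $z$ has $n$ quotients, each isomorphic to $\mathbb L$. So its dimension is $n'=n[\mathbb L:\mathbb F]$. A basis gives an additive bijection
$$\kappa:\Lambda_{\mathbb L}\to\mathbb F^{n'},\qquad\kappa(\varphi(a)y)=a\,\kappa(y).$$
Apply $\kappa$ at every antenna. One use of $\varphi(H)$ becomes $n'$ uses of the original noiseless channel $H$, with inputs in the original subfield $\mathbb F\subset\mathbb C$. The encoders and decoders are now $\mathbb Q$-linear.

**Step 2: finite constellations.** Let $\zeta=(\zeta_1,\dots,\zeta_\nu)$ be a transcendence basis of $\mathbb F$ over $\mathbb Q$. Let $\omega_1,\dots,\omega_q$ be a basis of $\mathbb F$ over $\mathbb Q(\zeta)$. Let $\mathcal Z(s,Q)$ be the set of integer polynomials in $\zeta$ with degree less than $s$ in each variable and coefficients bounded by $Q$ in absolute value.

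Fix a basis of $\mathbb L$ over $\mathbb Q(\zeta)$. Restrict each message symbol to have all its coordinates in $\mathcal Z(s,Q)$. The alphabet $\mathcal A_e$ of message $e$ then satisfies
$$\log|\mathcal A_e|=n'd_e\,q\,s^\nu\log(2Q+1).\tag{7}$$

Before $\kappa$ is applied, each antenna input is a sum of a fixed number of terms $f(\zeta)y$, with $f\in\mathcal Z(s,Q)$ and $y$ in a fixed finite subset of $\Lambda_{\mathbb L}$. Put $\epsilon=\zeta-\varphi(\zeta)$. Its components are divisible by $z$, so Taylor's formula terminates:
$$\kappa\big(f(\zeta)y\big)=\sum_{|\alpha|<n}(\partial^\alpha f)(\zeta)\ \kappa\big(\epsilon^\alpha y/\alpha!\big).$$

Thus every scalar input and every noiseless scalar output is a sum of a fixed number of derivatives $(\partial^\alpha f)(\zeta)$, each multiplied by a fixed element of $\mathbb F$. Write these finitely many elements in the basis $\omega$, with a common denominator $g\in\mathbb Z[\zeta]$. All inputs and noiseless outputs then lie in
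$$\Omega=g^{-1}\sum_{b=1}^q\omega_b\,\mathcal Z(s+c,\,C_sQ),$$
where $c$ is independent of $s$ and $Q$, and $C_s$ is independent of $Q$. Put $\Theta=|\Omega-\Omega|$. Then
$$\log\Theta\le q(s+c)^\nu\log(4C_sQ+1).\tag{8}$$

**Step 3: noise.** Fix $s$ and $Q$. Let $\delta_0$ be the least modulus of a nonzero element of $\Omega-\Omega$. Draw $\beta_1,\dots,\beta_m$ independently and uniformly from the unit disc. For each nonzero $\delta\in(\Omega-\Omega)^m$,
$$\Pr\Big\{\Big|\sum_l\beta_l\delta_l\Big|\le\varepsilon\Big\}\le(\varepsilon/\delta_0)^2 .$$
Take $\varepsilon=\delta_0\Theta^{-m/2}/2$. By the union bound, we can fix $\beta$ so that all these sums have modulus greater than $\varepsilon$.

Run $m$ independent copies of the code in superposition, with every transmitter sending $(m/\varepsilon)\sum_l\beta_lx^{(l)}$. The power is $O(m^4\Theta^m)$. At each receive antenna, distinct $m$-tuples of noiseless outputs give points more than $m$ apart. So each receiver recovers its outputs in all $m$ copies, and hence its symbols in $\mathcal A_e^m$, with error probability tending to zero uniformly in the messages as $m\to\infty$.

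Use independent random outer codes with uniform symbols in $\mathcal A_e^m$. By Fano's inequality and the channel coding theorem, the rates $(1-o(1))\,m\log|\mathcal A_e|/n'$ are simultaneously achievable. Take the largest $m$ allowed by the bound on the power, so that $m\sim\log P/\log\Theta$. By (7) and (8), message $e$ obtains at least
$$d_e\,\frac{s^\nu\log(2Q+1)}{(s+c)^\nu\log(4C_sQ+1)}$$
degrees of freedom. Let $Q\to\infty$ and then $s\to\infty$. $\square$

## 6. Consequences

### 6.1 Interference channels and X networks

**Corollary 8.** Consider a $K$-user MIMO interference channel with any antenna numbers and any cross matrices. For almost all direct matrices, $d\geq0$ is achievable if and only if there are random subspaces $V_k$ with
$$d_k\le\mathbb E\dim V_k,\qquad d_k+\mathbb E\dim\sum_{i\ne k}H_{ki}V_i\le N_k\qquad(1\le k\le K).$$

*Proof.* In (1), zero leakage on cross links forces $W_k\supseteq\sum_{i\ne k}H_{ki}V_i$. Conversely, replace $V_k$ by $0$ with a suitable probability so that $\mathbb E\dim V_k=d_k$, and let $W_k$ be that sum. Then (1) holds, because $\rho_{kk}\le\dim V_k$. $\square$

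So the dimension conditions for one-shot beamforming describe the information-theoretic region once they are required to hold only on average.

**Corollary 9.** For the generic X network with $A$ antennas at every node, the DoF region is the outer bound of [14]:
$$d\ge0,\qquad\sum_{j'}d_{j'i}+\sum_{i'}d_{ji'}-d_{ji}\le A\quad\text{for all }i,j.$$

*Proof.* Necessity follows from (1) and $\rho_{ji}\ge\dim V_i-\dim W_j$. For sufficiency, let $a_i$ and $b_j$ be the two sums, and draw $\omega$ uniformly from $[0,A]$. Let $V_i$ be the whole space if $\omega<a_i$, and let $W_j$ be the whole space if $\omega<A-b_j$. Let them be zero otherwise. Then $\mathbb E\rho_{ji}=(a_i+b_j-A)^+\le d_{ji}$, and (1) holds. $\square$

### 6.2 Computing the generic region

For an acyclic quiver, write $\beta\hookrightarrow\alpha$ if a general representation of dimension $\alpha$ has a subrepresentation of dimension $\beta$. Having such a subrepresentation is a closed condition defined over $\mathbb Q$. So in that case every representation of dimension $\alpha$ has one. Put
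$$\langle\beta,\gamma\rangle=\sum_x\beta_x\gamma_x-\sum_{x\to y}\beta_x\gamma_y.$$

Schofield [24, Theorems 3.3 and 5.4] proved that, for $0\le\beta\le\alpha$, the following are equivalent:

- $\beta\hookrightarrow\alpha$;
- $\operatorname{Ext}^1(B,C)=0$ for some representations $B,C$ of dimensions $\beta$ and $\alpha-\beta$;
- $\langle\beta',\alpha-\beta\rangle\ge0$ for all $\beta'\hookrightarrow\beta$.

If $H$ is generic, a generic change of basis at the vertices $e$ makes all entries of the network representation algebraically independent. Hence $\mathcal P=\operatorname{conv}\{\beta:\beta\hookrightarrow\alpha\}$, where $\alpha=\underline{\dim}\,E$. The third condition is a finite recursion. Together with (2), it computes the DoF region from the antenna numbers and $\mathcal E$ alone.

**Corollary 10.** Let $H$ be generic, with $M$ antennas at each transmitter and $N$ at each receiver.

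(a) If $(M+N)^2\le(K+1)MN$, the $K$-user interference channel has sum DoF $KMN/(M+N)$. So the conjecture of [10] holds throughout this regime.

(b) If $SM(N-M)\ge N^2$, the X network with $S$ transmitters and $D$ receivers has sum DoF
$$\frac{SDMN}{SM+(D-1)N}.$$

*Proof.* Consider a bipartite quiver with $a$ sources of dimension $M$, $b$ sinks of dimension $N$, and $c$ arrows. Suppose its symmetries are transitive on sources and on sinks, and that $aM^2+bN^2\le cMN$. We claim that every subrepresentation of a general representation satisfies
$$x:=\frac{\sum_i\dim V_i}{aM}\ \le\ y:=\frac{\sum_j\dim W_j}{bN}.\tag{9}$$

The subrepresentations maximizing $x-y$ are closed under sums. So there is a largest maximizing dimension vector $\beta$, and it is symmetric. If $x>y$ there, then
$$\begin{aligned}\langle\beta,\alpha-\beta\rangle&=aM^2x(1-x)+bN^2y(1-y)-cMNx(1-y)\\&<(aM^2+bN^2-cMN)\,x(1-y)\le0.\end{aligned}$$
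This contradicts Schofield's criterion and proves (9).

(a) Apply (9) to the cross links, with $a=b=K$ and $c=K(K-1)$. By (1), the sum DoF $d_\Sigma$ satisfies $Nd_\Sigma\le M(KN-d_\Sigma)$. For equality, use Corollary 8 with all $V_k$ full with probability $N/(M+N)$, and all zero otherwise.

(b) Apply (9) to the arrows $e\to j$ at one receiver, with $a=c=S$ and $b=1$. This gives $N\sum_iu_{ji}\le SMw_j$. Summing over $j$ and using (2) gives $N(D-1)d_\Sigma\le SM(DN-d_\Sigma)$.

For equality, put $d=MN/(SM+(D-1)N)$. With probability $(D-1)d/M$, take all $V_i$ and $W_j$ full. With probability $d/M$, take all $V_i$ full and all $W_j$ zero. Otherwise take all spaces zero. These probabilities are valid because $N\le SM$, and (1) holds with every $d_e=d$. $\square$

### 6.3 Four conjectured properties

The following properties were conjectured for generic wireless networks; see [9] and [15, §1]. We prove them for all single-hop unicast networks.

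**Corollary 11.** Fix any antenna numbers and any $\mathcal E$, and let the channel be generic.

1. *Duality.* Reversing all links and messages preserves the DoF region.
2. *Spatial scale invariance.* Multiplying every antenna number by a positive integer $q$ multiplies the region by $q$.
3. *Time variation.* The region is the same if the $H(t)$ are i.i.d., have a density with bounded support, and are known to all nodes at time $t$.
4. *Linearity.* In that time-varying model, linear beamforming over symbol extensions achieves the region.

*Proof.* (1) The leakage $\rho_{ji}$ is the rank of the form $y^*H_{ji}x$ on $W_j^\perp\times V_i$. So (1) is invariant under $(H,V,W)\mapsto(H^*,W^\perp,V^\perp)$.

(2) By additivity of $\operatorname{Ext}^1$, $\beta\hookrightarrow\alpha$ implies $q\beta\hookrightarrow q\alpha$. Conversely, any $\beta\hookrightarrow q\alpha$ occurs in $E^{\oplus q}$. Filtering by the summands shows that $\beta\in q\mathcal P(E)$. So $\mathcal P$ scales by $q$, and by (2) so does $\mathcal D$.

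(3) and (4), *achievability.* In Section 5, take $\zeta$ to be the entries of $H$, so that $\mathbb F=\mathbb Q(\zeta)$. After multiplication by $g$, Step 2 gives a $\mathbb Q$-linear code whose inputs and outputs are polynomials in $\zeta$ of degree less than $s+c$ in each variable. Regard $\zeta$ as indeterminates and extend scalars to $\mathbb C$.

Implement each of the $n'$ channel uses by $(s+c)^\nu$ time slots, sending in slot $t$ the value of the input polynomial at $H(t)$. Each receiver observes noisy values of its output polynomials at $(s+c)^\nu$ random points. The interpolation matrix is almost surely invertible. Zero forcing therefore yields $d_es^\nu/(s+c)^\nu$ DoF. Let $s\to\infty$.

(3), *converse.* Condition on the whole channel sequence and repeat Section 3.2. Bounded support allows a single choice of $\sigma$ and of the constant in $L_t$. Only the constant in Lemma 1 depends on $H(t)$.

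Fix $\theta$, and let $f$ be the support function of the generic polytope. Let $\mathcal H_C$ be the set of channels in the support for which $\theta\cdot\eta\le Lf(\theta)+C$ holds for all single-slot input laws of the form in Section 3.2. For a fixed law, only the $\eta_j$ depend on $H$. They do so continuously, because the inputs have finite variance and the noise is Gaussian [25]. So $\mathcal H_C$ is closed.

By Lemma 1, these sets increase to a set of full measure. Hence $\varepsilon_C=\Pr\{H(t)\notin\mathcal H_C\}\to0$ as $C\to\infty$. In the exceptional slots, (S2) gives $\theta\cdot\eta(t)=O_\theta(L_t)$. By Jensen's inequality, their average contribution is $O_\theta(\varepsilon_C\log P+1)$. Let $P\to\infty$ and then $C\to\infty$. $\square$
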